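\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathfrak L_0}
\newcommand{\lp}{\mathfrak L_1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}

\title[Non-degeneracy of band edges]{Non-degeneracy of band edges in every planar photonic crystal, up to finitely many quasi-momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study waves in a two-dimensional periodic medium, described by a divergence type operator with bounded measurable coefficients. The theory of waveguides in such media relies on a hypothesis: for fixed quasi-momentum along the guide, the band functions have non-degenerate extrema in the transverse quasi-momentum. We prove that this holds in every medium, apart from finitely many values of the longitudinal quasi-momentum in each bounded frequency range. The number of exceptions is bounded in terms of the frequency range and the bounds on the coefficients alone. As a consequence we obtain the number and the position of the TE-modes guided by a weak line defect, with no hypothesis on the band structure.
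\end{abstract}

\maketitle

\section{Introduction}

A line defect in a photonic crystal can guide light at frequencies which the crystal itself forbids. How many modes a weak defect guides, and how tightly it confines them, depends on the shape of the band functions at the edge of the gap. It is customary to assume that this shape is quadratic. The same assumption underlies effective masses and Green's function asymptotics; see \cite{Ku}.

Brown, Hoang, Plum, Radosz and Wood \cite{B17,B20} treated TE-modes for bounded measurable permittivities. They fix the quasi-momentum $k_1$ along the defect and count the guided modes under two hypotheses on the bands, viewed as functions of the transverse quasi-momentum $k_2$. No band may be constant, and the bands which reach the edge must do so quadratically. They remark that the second hypothesis is believed to be generic.

In this paper we show that neither hypothesis restricts the crystal. The first holds for every $k_1$. For the second, fix an energy $\Lambda$. Then, for all but at most $N$ values of $k_1$, every critical point of a band function below $\Lambda$ is non-degenerate and belongs to a simple eigenvalue (Theorem \ref{main}). The number $N$ depends on $\Lambda$ and on the bounds for the coefficients, but not on the geometry of the medium. The result covers TE-modes, TM-modes and Schr\"odinger operators, and no continuity of the coefficients is needed.

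Earlier results achieve non-degeneracy at internal edges by changing the medium. Klopp and Ralston \cite{KR} proved that edges are generically simple. Parnovski and Shterenberg \cite{PS} removed degeneracies by perturbations with a larger period. Recently Tao and Yang \cite{TY} proved the spectral edge conjecture for a residual set of potentials. These theorems concern the Hessian in all variables, about which we make no claim, but they give no information on a prescribed crystal. For a prescribed planar medium, Filonov and Kachkovskiy \cite{FK} showed that band extrema are isolated, and Shargorodsky and Sobolev \cite{SS} excluded constant bands. Both papers impose regularity conditions which a scalar principal coefficient with jumps does not satisfy. For generic measurable coefficients, constant bands are excluded in \cite{FH}.

A degenerate critical point gives a Floquet exponent of multiplicity at least three. If this happened for infinitely many $k_1$, there would be a complex curve of such exponents. We follow this curve towards lower real energies, allowing $k_1$ and $k_2$ to become complex. The curve can neither escape to infinity nor continue to arbitrarily negative energies, because in both regimes there is at most one conjugate pair of oscillating Bloch solutions with a given exponential growth (Theorem \ref{harnack}). We prove this last fact by counting saddle points of real solutions.

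The paper is organized as follows. Section \ref{s2} introduces the operators, and Section \ref{s3} defines the multiplicity of a Floquet exponent. Section \ref{s4} prepares the study of real solutions, with one technical proof deferred to Appendix \ref{app}. The bound on the number of Bloch solutions is proved in Section \ref{s5} and the main result in Section \ref{s6}. Section \ref{s7} applies it to line defects.

We note that Theorem \ref{harnack} is a continuum analogue of the Harnack property of the spectral curves of dimer models \cite{KOS}. For positive analytic potentials, the related $M$-curve property was proved by Ilina, Krichever and Nekrasov \cite{IKN}. The device of perforating the nodal domains and dividing by a positive multiplier is due to Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}; we change the values of the multiplier on the holes. Critical points for measurable coefficients are understood as in \cite{AM}.

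\section{The operator theoretic setting}\label{s2}

We consider the equation
\[
-\dv(A\nabla u)+Vu=\lambda\rho u\qquad\text{in }\R^2 .
\]
TE-modes in a crystal with permittivity $\eps_0$ correspond to $A=\eps_0^{-1}I$, $V=0$, $\rho=1$. TM-modes correspond to $A=I$, $V=0$, $\rho=\eps_0$.

\begin{assumption}\label{ass}
The coefficients are real, measurable and $\Z^2$-periodic, the matrix $A$ is symmetric, and for some $\kappa\ge1$
\[
\kappa^{-1}I\le A\le\kappa I,\qquad \kappa^{-1}\le\rho\le\kappa,\qquad |V|\le\kappa .
\]
\end{assumption}

A linear change of variables reduces any lattice, and any lattice direction of the guide, to this setting. Let $\Omega=(0,1)\times\R$. For $k_1\in\R$, let $H^1_{qp}(\Omega)$ consist of the $H^1$-functions with $u(1,x_2)=e^{ik_1}u(0,x_2)$. Let $\lo=\lo(k_1)$ be the self-adjoint operator in $L^2(\Omega,\rho\,dx)$ given by the form $\int_\Omega A\nabla u\cdot\nabla\bar u+V|u|^2$ on this space.

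The Floquet transform in $x_2$ decomposes $\lo$ into operators on the unit square which depend on $k_2\in\R$. Their eigenvalues can be labelled as real-analytic \emph{band functions} $\lambda_s(k_2)$, $s\in\mathbb N$, with analytic orthonormal \emph{Bloch functions} $\psi_s(k_2)$; see \cite[Theorem VII.3.9 and Remark VII.4.22]{Kato}. We extend $\psi_s(k_2)$ quasi-periodically to the plane.

We write $L_q=-\dv A\nabla+q$ for bounded periodic $q$, the main case being $q=V-\lambda\rho$. Solutions are weak solutions in $H^1_{loc}$. The disc with centre $x$ and radius $R$ is $B(x,R)$, and $B_R=B(0,R)$.

\section{Floquet-Bloch theory for complex quasi-momenta}\label{s3}

Let $k=\alpha-i\beta\in\C^2$ with $\alpha,\beta\in\R^2$. A \emph{Bloch solution} with quasi-momentum $k$ is a solution $f\ne0$ of $L_qf=0$ such that $f(x+\gamma)=e^{ik\cdot\gamma}f(x)$ for $\gamma\in\Z^2$. We call $\beta$ its \emph{growth vector}, and we call $k$ and $f$ \emph{oscillatory} if $\alpha\notin\pi\Z^2$. If $q$ is real, then $\bar f$ is a Bloch solution with quasi-momentum $-\bar k=-\alpha-i\beta$.

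The functions $p=e^{-ik\cdot x}f$ are the non-zero elements of the kernel of
\[
T=-(\nabla+ik)\cdot A(\nabla+ik)+q:\ H^1(\T^2)\to H^{-1}(\T^2).
\]
If $c\in L^\infty(\T^2)$ and $c\ge\kappa|\beta|^2+\|q\|_\infty+1$, then $T+c$ is coercive. As an operator on $L^2(\T^2)$, its inverse $G$ factors through the embedding $H^1\subset L^2$ and its adjoint. So the $j$-th singular value of $G$ is $O(1/j)$, with a constant depending only on $\kappa$ and on bounds for $k$ and $q$. We can therefore form the regularized determinant \cite{Si}
\[
D(k,q)={\det}_2(I-Gc)={\det}_2(GT).
\]
It is holomorphic in $(k,q)$, it is $2\pi\Z^2$-periodic in $k$, and it vanishes exactly when there is a Bloch solution. Another choice $c'$ multiplies $D$ by a non-vanishing holomorphic function, because $GT=\big(G(T+c')\big)(G'T)$ with an invertible first factor. Hence the \emph{multiplicity}
\[
m(k,q)=\text{order of vanishing of }D(k_1,\cdot\,,q)\text{ at }k_2
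\]
is well defined for all $k$ and $q$. When $q=V-\lambda\rho$ we write $D(k,\lambda)$ and $m(k,\lambda)$.

\begin{lemma}\label{det}
\begin{enumerate}
\item[(i)] For real $k$ and $\lambda$, the number $m(k,\lambda)$ is the sum over $s$ of the orders of vanishing of $\lambda_s(\cdot)-\lambda$ at $k_2$.
\item[(ii)] Let $q$ be real and $\dim\ker T=1$. Then there is a real periodic $w$ with $|w|\le1$ and $\partial_tD(k,q+tw)|_{t=0}\neq0$.
\item[(iii)] Every sequence of media satisfying Assumption \ref{ass} with the same $\kappa$ has a subsequence with the following property. On any bounded set of $(k,\lambda)$, and with $c$ a large constant, the determinants converge locally uniformly to the determinant of another such medium.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $c=c_0\rho$ with a large constant $c_0$. The eigenvalues of $Gc$ are $\mu_s=c_0/(\lambda_s-\lambda+c_0)$, and $D=\prod_s(1-\mu_s)e^{\mu_s}$.

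(ii) Let $p$ span the kernel of $T$, and let $p^*$ span the kernel of its transpose, which is the operator $T$ at $-k$. Choose a rank one operator $P$ on $L^2$ such that $T+P$ is invertible. Up to a non-vanishing factor, $D$ equals $\det(I-(T+P)^{-1}P)$. The derivative of this function in the direction $w$ is a non-zero multiple of $\int wpp^*$. The continuous function $pp^*$ is not identically zero, by unique continuation (see (P1) below). So we may take for $w$ the indicator function of a small disc in $\T^2$.

(iii) We pass to a subsequence along which $V_j$ and $\rho_j$ converge weak-$*$ and $A_j$ converges in the sense of homogenization \cite[Chapter 5]{JKO}. This means that if $u_j\rightharpoonup u$ in $H^1_{loc}$ and $\dv A_j\nabla u_j$ converges in $H^{-1}_{loc}$, then $A_j\nabla u_j\rightharpoonup A\nabla u$. The limit medium satisfies Assumption \ref{ass}.

Let $g_j\rightharpoonup g$ in $L^2(\T^2)$. The functions $e^{ik\cdot x}G_jg_j$ are bounded in $H^1_{loc}$, and each weak limit solves the limit equation. By uniqueness, $G_jg_j\to Gg$ in $L^2$. Thus $G_j\to G$ in norm. By the uniform bound on the singular values, the convergence holds in Hilbert--Schmidt norm. So the determinants converge pointwise and boundedly, and Vitali's theorem applies.
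\end{proof}

\section{Preparatory results}\label{s4}

In this section and the next, $q$ is real and $|q|\le M$. We use the estimates of De Giorgi, Nash and Moser \cite[Chapter 8]{GT} and the following two standard facts.

\smallskip
\noindent(P1) There is $r_0=r_0(\kappa,M)>0$ such that on each disc $B$ of radius at most $r_0$ the equation $L_q\phi=0$ has a solution with $\frac12\le\phi\le2$. If $L_qu=0$, then $\dv(\phi^2A\nabla(u/\phi))=0$ in $B$. Consequently $\sup_B|u|\le4\sup_{\partial B}|u|$, and a real solution without zeros on $\partial B$ has none in $B$. Harnack's inequality holds in $B$ with constants depending only on $\kappa$. Together with (P2) this gives unique continuation from open sets; see also \cite{Ale}.

\smallskip
\noindent(P2) Let $v$ be a real solution of $\dv(\sigma\nabla v)=0$ in a disc $B$, where $\sigma$ is symmetric and $K^{-1}I\le\sigma\le KI$. Let $\tilde v$ be the stream function which vanishes at the centre. Then
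\[
v+i\tilde v=\Phi\circ\chi ,
\]
where $\chi$ is a $K$-quasiconformal map of $B$ onto the unit disc, taking the centre to $0$, and $\Phi$ is holomorphic. We call this a \emph{chart} for $v$. The maps $\chi$ form a compact family. So a bounded sequence of solutions, with varying $\sigma$ and fixed $K$, has a subsequence along which $\chi$, $\chi^{-1}$ and $\Phi$ converge locally uniformly. See \cite[Chapters 3, 5 and 16]{AIM}.

\smallskip
A point $x$ is a \emph{saddle} of a non-constant solution $v$ if $\Phi'(\chi(x))=0$. This does not depend on the chart: it means that, in suitable topological coordinates about $x$, the function $v-v(x)$ is $\re z^l$ with $l\geq2$.

The following proposition removes the potential globally, at the price of some holes. It is proved in Appendix \ref{app}.

\begin{prop}\label{mult}
There are $C$ and $0<r<\min(r_0/8,1/100)$, depending only on $\kappa$ and $M$, with the following property. Let $u\not\equiv0$ be a real solution of $L_qu=0$ in $\R^2$. Among the points $y$ such that $u$ has no zero in $\bar B(y,8r)$, choose a maximal set $Y$ with mutual distances at least $16r$. For $y\in Y$ define the two \emph{holes}
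\[
H_{y,j}=\bar B\big(y+(-1)^j2re_1,\,r\big),\qquad j=1,2,
\]
and let $H$ be the union of all holes. Then there is a function $\varphi$ with $C^{-1}\le\varphi\le C$ such that $v=u/\varphi$ is continuous and
\begin{enumerate}
\item[(i)] $\dv(\varphi^2A\nabla v)=0$ in $\R^2\setminus H$;
\item[(ii)] $v=ju(y)$ on $H_{y,j}$;
\item[(iii)] $\|v\|_{H^1(B(y,4r))}\le C|u(y)|$ for $y\in Y$.
\end{enumerate}
\end{prop}

If $q\ge0$ we make a different choice. We let $Y=H=\emptyset$ and take for $\varphi$ a positive solution of $L_q\varphi=0$ in $\R^2$. It is obtained by solving the Dirichlet problem in $B_R$ with boundary value $1$, normalizing at the origin and using Harnack's inequality. Then $v=u/\varphi$ again satisfies (i). With either choice, the ratio $\sup\varphi/\inf\varphi$ on a disc is bounded in terms of the radius, so (P2) applies to $v$ on discs outside $H$. Saddles of $v$ always lie outside $H$.

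From now until the end of Section \ref{s5} we suppose that $f_1,f_2$ are oscillatory Bloch solutions with the same growth vector $\beta$, and that $f_1,\bar f_1,f_2,\bar f_2$ are linearly independent. Let $E$ be the four-dimensional real space of the functions $\re(c_1f_1+c_2f_2)$, normed by $(|c_1|^2+|c_2|^2)^{1/2}$. We fix $u\in E\setminus\{0\}$ and associate $Y,H,\varphi,v$ with it as above. For $\gamma\in\Z^2$ put
\[
u_\gamma=e^{-\beta\cdot\gamma}u(\cdot+\gamma),\qquad v_\gamma=e^{-\beta\cdot\gamma}\,a_\gamma\, v(\cdot+\gamma),
\]
where $a_\gamma$ is the mean of $\varphi$ over $B(\gamma,1)$. The map $u\mapsto u_\gamma$ multiplies $c_1$ and $c_2$ by characters of $\Z^2$. Hence it is an isometry of $E$, and
\begin{equation}\label{rec}
\{\gamma:\|u_\gamma-u\|<\epsilon\}\ \text{ is relatively dense for every }\epsilon>0 .
\end{equation}
Both characters are non-trivial, so the mean of $u_\gamma(x)$ over $\gamma$ is zero. In view of \eqref{rec}, every non-zero element of $E$ therefore takes both signs.

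\begin{lemma}\label{hull}
Every sequence in $\Z^2$ has a subsequence along which $u_\gamma\to u_\infty\in E\setminus\{0\}$, the sets $H-\gamma$ converge locally to a union $H_\infty$ of disjoint discs, and $v_\gamma\to v_\infty$ locally uniformly outside $H_\infty$. The function $v_\infty$ has the same sign as $u_\infty$ and is not constant on any disc outside $H_\infty$. In particular, $v$ is not constant on any disc outside $H$.
\end{lemma}

\begin{proof}
The quotient $v_\gamma/u_\gamma$ is locally bounded above and below by positive constants, uniformly in $\gamma$. Together with (P2), this gives the convergence and the statement on the sign. Locally $v_\infty$ has the form $\re\Phi\circ\chi$. So if it is constant on a disc, it is constant on the connected set $\R^2\setminus H_\infty$.

If this constant is zero, then $u_\infty=0$ by unique continuation, which is false. If it is positive, say, then $u_\infty>0$ outside $H_\infty$. Each hole lies in a larger disc in which $u_\infty$ does not change sign. Hence $u_\infty\ge0$ everywhere, which is false too.
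\end{proof}

A \emph{positive tract} at level $t$ is a component of $\{v>t\}$, and a \emph{negative tract} is a component of $\{v<t\}$. Two tracts of the same sign are nested or disjoint.

\begin{lemma}\label{trees}
If an open set $U$ contains $\nu$ saddles of $v$, then at least $\nu/2$ pairwise disjoint tracts of the same sign meet $U$.
\end{lemma}

\begin{proof}
At each of the saddles choose four consecutive sectors, in which $v$ is alternately above and below its value at the saddle. For each level $t$ define two graphs $\mathcal G_t^+$ and $\mathcal G_t^-$, possibly with loops. Their vertices are the positive, respectively negative, tracts at level $t$. Their edges are the given saddles at this level, each joining the tracts which contain its two chosen sectors of that sign.

Take a maximal forest in $\mathcal G_t^+$. We claim that the remaining saddles form a forest in $\mathcal G_t^-$. Otherwise they contain a cycle; let $x$ be one of its edges. Together with edges of the forest, $x$ also closes a cycle in $\mathcal G_t^+$. The two cycles give closed curves which, apart from their saddles, run in $\{v<t\}$ and $\{v>t\}$ respectively. These curves meet only at $x$, and they cross there. This is impossible in the plane.

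After replacing $v$ by $-v$ if necessary, we thus have at least $\nu/2$ edges which form forests in the graphs $\mathcal G_t^+$. Let $\mathcal T$ be the set of their endpoints, and let $b(t)$ be the number of components of $\{v>t\}$ which contain a member of $\mathcal T$. Let $t$ decrease from $+\infty$, where $b=0$. The number $b$ can increase only at the levels of the inclusion-minimal members of $\mathcal T$, and by at most one for each of them. Just below a level, $b$ drops by at least the number of selected edges at that level. Since $b\ge0$, there are at least $\nu/2$ minimal members. They are pairwise disjoint and meet $U$.
\end{proof}

\section{Upper bound on the number of Bloch solutions}\label{s5}

Let $\nu(R)$ be the number of saddles of $v$ in $B_R$, and let $h(R)$ be the number of points of $Y$ in $B_R$. We compare these numbers in both directions.

\begin{lemma}\label{count}
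There is a constant $C_u$ such that $\nu(R-1)\le4h(R+1)+C_uR$ for $R\ge2$.
\end{lemma}

\begin{proof}
For $x$ with $\operatorname{dist}(x,H)\ge r$, take a chart for $v$ on $B(x,r/2)$ and let $\Gamma_x=\chi^{-1}(\{|z|=\frac12\})$. By equicontinuity, $\Gamma_x$ surrounds $B(x,\delta)$ for some $\delta>0$ independent of $x$.

The number of local extrema of $v|_{\Gamma_x}$ has a bound $N_0$ independent of $x$. Indeed, suppose that it tends to infinity along a sequence of points. Translate these points to the unit square and apply Lemma \ref{hull}. The normalized functions $\Phi_j$ subconverge to a non-constant $\Phi$, and $\re\Phi$ is not constant on $|z|=\frac12$. The functions $\partial_\theta\re\Phi_j(e^{i\theta}/2)$ extend holomorphically in $\theta$ and converge near the real axis to a non-zero limit. By Hurwitz's theorem they have boundedly many zeros in a period, a contradiction.

A tract which meets both $B(x,\delta)$ and the complement of $B(x,r/2)$ meets $\Gamma_x$. It therefore contains a local extremum of $v|_{\Gamma_x}$. So at most $N_0$ disjoint tracts can do this.

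Let $\mathcal D$ be the union of $\bar B_R$ and of those discs $\bar B(y,4r)$, $y\in Y$, which meet it. Then $\partial\mathcal D$ lies in $R\le|x|\le R+8r$ and has distance at least $r$ from $H$. It can be covered by $O(R)$ discs $B(x,\delta)$ centred on it.

Consider a family of disjoint tracts which meet $B_{R-1}$. By the above, $O(R)$ of them meet $\partial\mathcal D$. The others lie in $\mathcal D$. By the maximum principle and Lemma \ref{hull}, each of these meets a hole, and it then contains that hole, since $v$ is constant there. So there are at most $2h(R+1)$ of them. Now apply Lemma \ref{trees}.
\end{proof}

\begin{lemma}\label{plateau}
For every $N_1$ there is $R_1=R_1(N_1,\kappa,M)$ such that, if $|\beta|\ge R_1$, then $v$ has at least $N_1$ saddles in $B(y,10)$ for each $y\in Y$.
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence of coefficients and solutions $u_j$ with $|\beta_j|\to\infty$. After a translation and a normalization we have $y=0$ and $u_j(0)=1$. Put $\tau_j=\log\sup_{B_6}|u_j|$.

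Let $e\in\{\pm e_1,\pm e_2\}$. Translation by $e$ acts on the four-dimensional space $E$ with eigenvalues of modulus $e^{\beta\cdot e}$. The Cayley--Hamilton theorem gives
\[
u(x)=\sum_{l=1}^4b_l\,u(x+le),\qquad |b_l|\le6e^{-l\beta\cdot e}.
\]
Choosing $e$ with $\beta_j\cdot e\ge|\beta_j|/2$ and $x=0$, we find $\tau_j\ge|\beta_j|/2-\log24$, so $\tau_j\to\infty$. Repeated use of the same identity gives $\sup_{B_{10}}|u_j|\le e^{C(1+|\beta_j|)}\sup_{[-2,2]^2}|u_j|$. Hence
\begin{equation}\label{apriori}
\sup_{B_{10}}|v_j|\le e^{C\tau_j}.
\end{equation}

Along a subsequence the holes converge to a set $H_\infty$, and the fewer than $N_1$ saddles in $B_{10}$ converge to a finite set $S$. The open set $U=B_{10}\setminus(H_\infty\cup S)$ is connected. Call a disc $B\Subset U$ \emph{quiet} if $\log\osc_{B'}v_j=o(\tau_j)$ for every disc $B'\Subset B$.

We first find a quiet disc. By Proposition \ref{mult}, a subsequence of $v_j$ converges weakly in $H^1(B_{4r})$. The limit equals $1$ on one hole and $2$ on the other. Being in $H^1$, it is not constant on the connected complement of these holes in $B_{4r}$. By (P2) it is not constant on any disc there, and the convergence there is locally uniform. So every disc $B_0\Subset B_{4r}\cap U$ is quiet, and the $v_j$ are bounded on it.

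Next we show that a disc $B\Subset U$ which contains a quiet disc $B_0$ is quiet. For large $j$ take charts $\Phi_j\circ\chi_j$ on $B$. Since $B$ contains no saddle, the functions $\ell_j=\tau_j^{-1}\log|\Phi_j'|$ are harmonic. By \eqref{apriori} they are locally bounded above. Thus every subsequence has a further subsequence along which $\chi_j\to\chi$ and $\ell_j\to\ell$ locally uniformly, where $\ell$ is harmonic or identically $-\infty$. Cauchy's estimate and integration along paths then give
\[
\tau_j^{-1}\log\osc_{B'}v_j\to\sup_{\chi(B')}\ell\qquad\text{for every disc }B'\Subset B .
\]
As $B_0$ is quiet, $\ell=0$ on $\chi(B_0)$. Hence $\ell\equiv0$, and $B$ is quiet.

Using chains of discs we conclude that $|v_j|\le e^{o(\tau_j)}$ on compact subsets of $U$. The same then holds for $u_j$. Every point of $\bar B_6$ lies inside a circle in $U$ of radius at most $2r$. So (P1) gives $\sup_{B_6}|u_j|\le e^{o(\tau_j)}$, contrary to the definition of $\tau_j$.
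\end{proof}

We can now prove the first main result.

\begin{theorem}\label{harnack}
There is $R_0=R_0(\kappa,M)$ with the following property. Let $q$ be real and periodic with $|q|\le M$, and suppose that $q\ge0$ or $|\beta|\ge R_0$. Then the oscillatory Bloch solutions of $L_qf=0$ with growth vector $\beta$ span a space of dimension at most two.
\end{theorem}

\begin{proof}
Conjugation pairs off the oscillatory quasi-momenta modulo $2\pi\Z^2$, without fixed points. So if the dimension exceeds two, there is a space $E$ as in Section \ref{s4}.

We first show that, for every $u\in E\setminus\{0\}$,
\begin{equation}\label{few}
\nu(R)=O(R)\qquad(R\to\infty).
\end{equation}
If $q\ge0$, then $Y=\emptyset$ and this is Lemma \ref{count}. Otherwise, let $C_1=C_1(r)$ bound the number of points of $Y$ in any disc of radius $10$. Put $N_1=4C_1+1$ and $R_0=R_1(N_1,\kappa,M)$. Lemmas \ref{count} and \ref{plateau} give
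\[
N_1h(R-11)\le C_1\nu(R-1)\le4C_1h(R+1)+O(R).
\]
Since $Y$ is separated, $h(R+1)-h(R-11)=O(R)$. Hence $h(R)=O(R)$, and \eqref{few} follows from Lemma \ref{count}.

We now choose $u$ so that \eqref{few} fails. Let $\phi$ be as in (P1) on $B_r$. For $u\in E$ let $F_u=\Phi\circ\chi$ be the function which (P2) associates with $u/\phi$. It depends linearly on $u$, and $F_u(0)$ is real. Take points $x_j\to0$, $x_j\neq0$. The equations $F_u(0)=F_u(x_j)=0$ are three real conditions, so they have a solution of norm one in $E$. Let $u$ be a limit of these solutions. By unique continuation its chart is not identically zero, and by Hurwitz's theorem it satisfies $\Phi(0)=\Phi'(0)=0$. Thus $u(0)=0$, and at least four nodal sectors of $u$ meet at $0$.

We claim that for some $\epsilon>0$ the function $v$ has a saddle in $B(\gamma,r)$ whenever $\|u_\gamma-u\|<\epsilon$. Suppose not, and take a sequence of counterexamples with $u_\gamma\to u$. Eventually $u_\gamma$ has a zero in $B_r$. The holes have distance at least $5r$ from the zeros, so they stay away from $B(\gamma,r)$. By Lemma \ref{hull}, the charts of $v_\gamma$ on $B_r$ subconverge to the chart of a function with the same sign as $u$. This function has a saddle at $0$. By Hurwitz's theorem, $v_\gamma$ has a saddle in $B_r$ for large $\gamma$ in the sequence, a contradiction.

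By the claim and \eqref{rec}, $\nu(R)\ge cR^2$ for large $R$, with some $c>0$. This contradicts \eqref{few}.
\end{proof}

\section{Upper bound on the number of degenerate quasi-momenta}\label{s6}

We turn Theorem \ref{harnack} into a bound on multiplicities.

\begin{lemma}\label{finite}
If $q$ is real, then $m(k,q)<\infty$ for all $k\in\C^2$.
\end{lemma}

\begin{proof}
Otherwise, by analytic continuation, there is a Bloch solution for the given $k_1$ and every $k_2\in\C$. Fixing a large $\beta_2$ and varying $\alpha_2$ contradicts Theorem \ref{harnack}.
\end{proof}

\begin{prop}\label{two}
Let $q$ be real with $|q|\le M-1$, and let $k^0=\alpha^0-i\beta^0$. Suppose that $q\ge1$ or $|\beta^0|>R_0(\kappa,M)$. Then $m(k^0,q)\le2$. If $k^0$ is oscillatory, then $m(k^0,q)\le1$.
\end{prop}

\begin{proof}
Let $m=m(k^0,q)\geq1$, and let $w$ be real and periodic with $|w|\le1$. Choose a small bidisc $U_1\times U_2$ about $k^0$ such that, for small real $t$, Theorem \ref{harnack} applies to $q+tw$ on this bidisc and $D(k_1,\cdot\,,q+tw)$ has exactly $m$ zeros in $U_2$ for $k_1\in U_1$. Let $b_1\le\dots\le b_m$ be the values of $\beta_2$ at these zeros. They are continuous functions of $(k_1,t)$.

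Let $J\subset U_1$ be a segment parallel to the real axis such that $J\times U_2$ is disjoint, modulo $2\pi\Z^2$, from its image under $k\mapsto-\bar k$. All points of $J\times U_2$ are oscillatory. By Theorem \ref{harnack}, two different zeros of $D$ in this set have different values of $\beta_2$. Therefore, for fixed $t$:
\begin{enumerate}
\item[(a)] each $b_i$ is injective on $J$;
\item[(b)] if the $m$ zeros are distinct at every point of $J$, then $b_i(k_1)<b_{i+1}(k_1')$ for all $k_1,k_1'\in J$.
\end{enumerate}

Suppose first that $k^0$ is oscillatory and $m\ge2$. If the bidisc is small, every segment $J\subset U_1$ parallel to the real axis is admissible. By Theorem \ref{harnack}, the kernel of $T$ at $k^0$ is one-dimensional. Choose $w$ as in Lemma \ref{det}(ii). The equation $D(k_1^0,k_2,q+tw)=0$ can then be solved for $t$ as a function of $k_2$, and this function vanishes to order $m$ at $k_2^0$. So for small $t\neq0$ the zeros over $k_1^0$ are distinct. For such $t$ the discriminant of the $m$ zeros is a non-zero holomorphic function of $k_1$, and its own zeros are isolated.

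Let $J$ be a closed segment with midpoint $k_1^0$. We apply (b) to translates of $J$ which avoid the zeros of the discriminant. Letting these translates tend to $J$, and then $t\to0$, we obtain $\max_Jb_1\le\min_Jb_2$ at $t=0$. But $b_1(k_1^0)=b_2(k_1^0)$. So $b_1$ has a maximum at the midpoint of $J$, which contradicts (a). This proves the second assertion.

Now let $\alpha^0\in\pi\Z^2$ and $m\ge3$. Take $t=0$ and $J=k_1^0+(0,\theta)$ with a small $\theta>0$. This segment is admissible, and the zeros over it are simple by what we have just proved. By (b),
\[
b_1(k_1')<b_2(k_1)<b_3(k_1')\qquad(k_1,k_1'\in J).
\]
As $k_1'\to k_1^0$, both outer terms tend to $\beta_2^0$. Thus $b_2$ is constant on $J$, which contradicts (a).
\end{proof}

We now state the main result of the paper.

\begin{theorem}\label{main}
For all $\kappa\ge1$ and $\Lambda\in\R$ there is a number $N=N(\kappa,\Lambda)$ such that the following holds for every medium satisfying Assumption \ref{ass}.
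\begin{enumerate}
\item[(i)] There are at most $N$ points $(k,\lambda)\in(\C/2\pi\Z)^2\times(-\infty,\Lambda]$ with $m(k,\lambda)\ge3$.
\item[(ii)] For every real $k_1$, no band function is constant.
\item[(iii)] There is a set $X\subset\R/2\pi\Z$ of at most $N$ points with the following property. If $k_1\notin X$, $\lambda_s(k_2)\le\Lambda$ and $\lambda_s'(k_2)=0$, then
\[
\lambda_s''(k_2)\neq0\qquad\text{and}\qquad\lambda_{s'}(k_2)\ne\lambda_s(k_2)\quad\text{for all }s'\neq s .
\]
\end{enumerate}
In particular, for $k_1\notin X$ each gap edge of $\lo(k_1)$ below $\Lambda$ is attained at finitely many points $k_2$ modulo $2\pi$, at each of them by a single band, and non-degenerately.
\end{theorem}

\begin{proof}
By Lemma \ref{det}(i), part (ii) follows from Lemma \ref{finite}, and part (iii) follows from part (i). To prove (i), consider the analytic set
\[
\mathcal Z=\{(k,\lambda)\in(\C/2\pi\Z)^2\times\C:\ m(k,\lambda)\ge3\}.
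\]
Locally it is the zero set of the map $\mathcal F=(D,\partial_{k_2}D,\partial_{k_2}^2D)$ from $\C^3$ to $\C^3$.

If $\lambda\le-\kappa(\kappa+1)$, then $V-\lambda\rho\ge1$. By Proposition \ref{two}, $\mathcal Z$ has no point with such a value of $\lambda$. For $-\kappa(\kappa+1)\le\lambda\le\Lambda$, the same proposition bounds $|\beta|$ on $\mathcal Z$ in terms of $\kappa$ and $\Lambda$. Hence, for every $\Lambda$,
\begin{equation}\label{compact}
\mathcal Z\cap\{\lambda\in(-\infty,\Lambda]\}\ \text{ lies in a compact set depending only on $\kappa$ and $\Lambda$.}
\end{equation}

Suppose that an irreducible component $\mathcal C$ of $\mathcal Z$ has positive dimension and contains a point with real $\lambda$. If $\lambda$ is constant on $\mathcal C$, then $\mathcal C$ is compact by \eqref{compact}. The functions $e^{ik_1}$ and $e^{ik_2}$ are then constant on $\mathcal C$ by the maximum principle, which is absurd. So $\lambda$ is a non-constant holomorphic function on $\mathcal C$, and hence an open map. By \eqref{compact} and the closedness of $\mathcal C$, there is a smallest real value which $\lambda$ takes on $\mathcal C$. By openness it also takes smaller real values, a contradiction.

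Thus every point of $\mathcal Z$ with real $\lambda$ is isolated in $\mathcal Z$. By \eqref{compact}, only finitely many of these points have $\lambda\le\Lambda$.

It remains to show that their number is bounded independently of the medium. Suppose that it tends to infinity along a sequence of media. By Lemma \ref{det}(iii) we may assume that $\mathcal F_j\to\mathcal F$ uniformly near the compact set in \eqref{compact}, where $\mathcal F$ belongs to a limit medium. The points in question accumulate only at zeros of $\mathcal F$ with real $\lambda\le\Lambda$. These zeros are isolated and finite in number. By Rouch\'e's principle for holomorphic maps \cite[\S10.3]{Ch}, the number of zeros of $\mathcal F_j$ near each of them is eventually at most the local degree of $\mathcal F$. This is a contradiction.
\end{proof}

\begin{remark}
The set $X$ cannot be omitted. For the Laplacian and $k_1=\pi$, two bands have a common minimum at $k_2=0$. Part (i) also shows that, below $\Lambda$, three bands meet at no more than $N$ points of the Brillouin zone. By Thomas's argument \cite{Th}, part (ii) implies that $\lo(k_1)$ and the operator in the whole plane have purely absolutely continuous spectrum.
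\end{remark}

\section{The number of guided modes}\label{s7}

We return to TE-modes, so that $A=\eps_0^{-1}I$, $V=0$ and $\rho=1$. Let $\eps_1\in L^\infty(\R^2)$ be $1$-periodic in $x_1$, and let $\lp(k_1)$ be the corresponding operator on the strip. Put
\[
W=\frac1{\eps_0}-\frac1{\eps_1},\qquad\eta=\|W\|_\infty .
\]
Let $(\Lambda_0,\Lambda_1)$ be a gap between two bands of $\lo(k_1)$, with $\Lambda_1\le\Lambda$ and $k_1\notin X$. By Theorem \ref{main}, the edge $\Lambda_1$ is attained at finitely many distinct points $\xi_1,\dots,\xi_n$ of $\R/2\pi\Z$. At $\xi_j$ it is attained by a single band, whose second derivative $d_j$ is positive. Let $\psi_j$ be the corresponding Bloch function.

The count in the next theorem is the one obtained in \cite{B20} under the two hypotheses recalled in the introduction. We include a short proof, which also locates the eigenvalues.

\begin{theorem}\label{modes}
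Let $\kappa^{-1}\le\eps_0\le\kappa$, and let $k_1$, $\Lambda_0$, $\Lambda_1$ be as above. For each $a>0$ there is $\eta_0>0$ with the following property. Suppose that
\begin{enumerate}
\item[(i)] $\eps_1\ge\eps_0$, with strict inequality on some disc;
\item[(ii)] $\eps_1=\eps_0$ for $|x_2|>a$;
\item[(iii)] $\eta<\eta_0$.
\end{enumerate}
Then $\lp(k_1)$ has exactly $n$ eigenvalues in $(\Lambda_0,\Lambda_1)$, counted with multiplicity. They are
\[
\Lambda_1-\sigma_j^2\,\big(1+O(\eta)\big),\qquad j=1,\dots,n,
\]
where $\sigma_1\ge\dots\ge\sigma_n>0$ are the eigenvalues of the matrix with entries
\[
(4d_id_j)^{-1/4}\int_\Omega W\,\nabla\psi_i\cdot\overline{\nabla\psi_j}\,dx .
\]
Neither $\eta_0$ nor the implied constant depends on the shape of the defect.
\end{theorem}

\begin{proof}
Let $Q=W^{1/2}\nabla:H^1_{qp}(\Omega)\to L^2(\Omega)^2$. The Birman--Schwinger operator $\mathcal K(\lambda)=Q(\lo-\lambda)^{-1}Q^*$ is bounded, self-adjoint, norm continuous and non-decreasing in the gap. The map $u\mapsto Qu$ is a bijection from $\ker(\lp-\lambda)$ onto $\ker(\mathcal K(\lambda)-1)$. The Bloch expansion gives
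\[
\langle\mathcal K(\lambda)g,g\rangle=\frac1{2\pi}\sum_s\int\frac{|\langle g,Q\psi_s(k_2)\rangle|^2}{\lambda_s(k_2)-\lambda}\,dk_2 ,
\]
where the integral is over a period interval whose endpoints avoid the $\xi_j$. For $\lambda=-1$ the same expression is at most $\kappa\eta\|g\|^2$.

Put $\delta=\Lambda_1-\lambda$ and $\delta_0=(\Lambda_1-\Lambda_0)/2$. The bands below the gap contribute negative terms. Comparing the other terms with those at $\lambda=-1$, we get $\mathcal K(\lambda)\le C\eta$ for $\delta\ge\delta_0$.

Let $\delta\le\delta_0$. By the same comparison, all contributions are $O(\eta)$ except those of the edge bands near the $\xi_j$. There we substitute $\lambda_s(k_2)-\Lambda_1=t^2$ on a symmetric interval in $t$, and expand the numerator and the Jacobian at $t=0$. By (ii), their derivatives are $O(\eta)\|g\|^2$. The linear term integrates to zero, and the quadratic remainder gives a bounded integrand. Hence, in norm,
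\[
\mathcal K(\lambda)=\delta^{-1/2}\mathcal S+O(\eta),\qquad \mathcal S=\sum_{j=1}^n(2d_j)^{-1/2}\langle\,\cdot\,,Q\psi_j\rangle\,Q\psi_j .
\]

The vectors $Q\psi_j$ are linearly independent. Indeed, if $Q\psi=0$ for a combination $\psi$ of the $\psi_j$, then $\psi$ is constant on a disc. As $\Lambda_1>0$, the equation forces this constant to be zero. So $\psi=0$ by unique continuation, and the combination is trivial because the multipliers $e^{i\xi_j}$ are distinct. Thus $\mathcal S$ has rank $n$, and its non-zero eigenvalues are the $\sigma_j$.

Let $\mu_1(\lambda)\ge\mu_2(\lambda)\ge\dots$ be the max-min values of $\mathcal K(\lambda)$. For small $\eta$ we have $\mu_1<1$ when $\delta\ge\delta_0$, and $\mu_{n+1}<1$ throughout the gap. For $j\le n$ and $\delta\le\delta_0$ we have $\mu_j=\delta^{-1/2}\sigma_j+O(\eta)$, which tends to infinity as $\delta\to0$. So each of the continuous non-decreasing functions $\mu_1,\dots,\mu_n$ takes the value $1$. It does so only once, since $\lp$ cannot have an interval of eigenvalues. Solving $\mu_j=1$ for $\delta$ completes the proof.
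\end{proof}

\appendix

\section{Proof of Proposition \ref{mult}}\label{app}

We adapt the construction of \cite{LMNN}. The constants $c,C,C_0,C_2$ below depend only on $\kappa$. Let $r<\min(r_0/8,1/100)$, let $Z$ be the zero set of $u$, and put $\mathcal O=\R^2\setminus(Z\cup H)$.

By the maximality of $Y$, each disc $B(x,18r)$ contains a point $z$ which is a zero of $u$ or the centre of a hole. By (P1), every circle about $z$ of radius less than $r$ meets $Z\cup H$. Let $f\in C_c^\infty(\mathcal O)$. Then $f$ vanishes somewhere on each of these circles, so
\[
\|f\|_{L^2(B(z,r))}\le2\pi r\|\nabla f\|_{L^2(B(z,r))}.
\]
We combine this with Poincar\'e's inequality on $B(x,19r)$ and sum over a covering of the plane. This gives
\begin{equation}\label{poin}
\|f\|_{L^2}\le C_0r\|\nabla f\|_{L^2}\qquad(f\in H^1_0(\mathcal O)).
\end{equation}

Let $\mathcal O_R=\mathcal O\cap B_R$, and let $G_R$ be the Dirichlet Green operator of $-\dv A\nabla$ on $\mathcal O_R$. Put $w=G_R1\geq0$, extended by zero, and $\zeta=e^{-\theta|x-x_0|/r}$. Testing with $w\zeta^2$ yields
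\[
\int A\nabla(w\zeta)\cdot\nabla(w\zeta)=\int w\zeta^2+\int w^2A\nabla\zeta\cdot\nabla\zeta .
\]
For small $\theta=\theta(\kappa)$, inequality \eqref{poin} lets us absorb the last term. We obtain $\|w\zeta\|_{L^2}\le Cr^2\|\zeta\|_{L^2}\le Cr^3$. Since $-\dv A\nabla w\le1$ in the whole plane, local boundedness of subsolutions gives $w\le C_2r^2$ near the arbitrary point $x_0$. Therefore
\begin{equation}\label{green}
\|G_R\|_{L^\infty\to L^\infty}\le C_2r^2 .
\end{equation}

Choose cut-off functions $0\le\zeta_{y,j}\le1$ which equal $1$ on $H_{y,j}$, vanish at distance $r/2$ or more from it, and have gradients bounded by $C/r$. Set
\[
g=1+\sum_{y,j}\zeta_{y,j}\Big(\frac{u}{j\,u(y)}-1\Big).
\]
By the inequalities of Harnack and Caccioppoli, $c\le g\le1/c$ for some $c\in(0,1)$, and both $g$ and $u/u(y)$ are bounded in $H^1(B(y,4r))$.

Let $g_R$ solve $\dv A\nabla g_R=0$ in $\mathcal O_R$ with $g_R-g\in H^1_0(\mathcal O_R)$. By the maximum principle, $c\le g_R\le1/c$. We now fix $r$ so small that $C_2Mr^2\le c^2/4$. By \eqref{green}, the equation $\varphi_R=g_R-G_R(q\varphi_R)$ is solved by a Neumann series, and
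\[
c/2\le\varphi_R\le2/c .
\]
Extend $\varphi_R$ by $g$ outside $\mathcal O_R$. Testing with $(\varphi_R-g)\zeta^2$, for a cut-off function $\zeta$, bounds $\varphi_R$ in $H^1$ on every unit disc, in terms of $\kappa$ and $M$ only. Let $\varphi$ be a weak limit as $R\to\infty$. It satisfies the same bounds, solves $L_q\varphi=0$ in $\mathcal O$, and equals $g$ on $H$. This proves (ii) and (iii).

To prove (i), let $\zeta\in C_c^\infty(\R^2\setminus H)$. The function $u\zeta$ is continuous and vanishes on $Z\cup H$, so it belongs to $H^1_0(\mathcal O)$. We test the equation for $\varphi$ with $u\zeta$ and the equation for $u$ with $\varphi\zeta$. Subtracting the results gives
\[
0=\int A(\varphi\nabla u-u\nabla\varphi)\cdot\nabla\zeta=\int\varphi^2A\nabla v\cdot\nabla\zeta .
\]
Finally, $v$ is continuous outside $H$ by interior regularity. It is continuous at $\partial H$ by boundary regularity for constant Dirichlet data on a circle. \qed

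\end{document}
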